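# A Constant-Factor Approximation for Min-Sum $k$-Clustering with Outliers via Multiple Swaps

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study Min-Sum $k$-Clustering with Outliers: discard at most $z$ points and split the rest into $k$ clusters, minimizing the sum of all distances inside clusters. We give a deterministic polynomial-time constant-factor approximation that respects both $k$ and $z$. It applies to every metric and to squared Euclidean distances in any dimension. The best earlier algorithm, by Banerjee, Ostrovsky, and Rabani (2021), discards an additional $\epsilon$-fraction of the points and has ratio $O(1/\epsilon^3)$. Our main tool is an exchange forest between two clusterings, inspired by Friggstad and Wu's multiple-swap analysis of capacitated facility location. We use it to remove clusters while keeping the outliers balanced, and again to show that the instances on which one cluster too many remains can be handled by dynamic programming.

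## 1 Introduction

Min-sum clustering charges for every pair of points placed together. We are given a set $V$ of $n$ points with symmetric distances $d\ge 0$, where $d(x,x)=0$ and
$$d(x,y)\le \rho\,\big(d(x,v)+d(v,y)\big)\qquad\text{for all }x,y,v\in V$$
for a fixed integer $\rho\ge1$. Metrics have $\rho=1$, and squared Euclidean distances have $\rho=2$.

For $C\subseteq V$, let $w(C)=\sum_{\{x,y\}\subseteq C}d(x,y)$. A *solution* is a family $P$ of disjoint nonempty subsets of $V$, called clusters. It *covers* the points of its clusters, and $\mathrm{cost}(P)=\sum_{C\in P}w(C)$.

In Min-Sum $k$-Clustering with Outliers (MSC-O), we are also given integers $1\le k\le n$ and $0\le z<n$. The goal is to find a cheapest solution that has at most $k$ clusters and covers at least $m:=n-z$ points. Let $\mathrm{opt}$ denote its cost. Throughout, $O(\cdot)$ and $\Omega(\cdot)$ hide constants that depend only on $\rho$.

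### 1.1 Our Results and Techniques

We prove two theorems.

**Theorem 1.** *A solution with at most $k+1$ clusters, at most $z$ outliers, and cost $O(\mathrm{opt})$ can be found in deterministic polynomial time.*

**Theorem 2.** *There is a deterministic polynomial-time $O(1)$-approximation for MSC-O.*

Theorem 2 is the main result, and Theorem 1 is a step towards it. The constants are large and we have not optimized them.

We start from the analysis of Friggstad and Wu [12]. They cut an exchange forest into swaps that open and close many facilities, use the uniform opening cost to reduce the accounting to counting nodes, and combine swaps so that their effects on the outliers cancel. The last step goes back to [11]. In our setting, a uniform opening cost $\lambda$ arises by relaxing the bound on $k$ in the manner of Jain and Vazirani [13]. We build the forest between two solutions of the relaxed problem and perform some of its swaps.

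The forest of [12] is the support of a transportation problem. That construction does not carry over, because the cost of joining a cluster depends on its size. Instead, each cluster selects a random point that it shares with a smaller cluster of the other solution, and makes that cluster its parent. This leads to Theorem 1.

The extra cluster is needed only when the dual solution is nearly tight for both our clustering and the optimum. A second exchange forest shows that the two then differ mainly in which dense sets of points they use. If a used and an unused dense set are close, points of the unused one make up for lost coverage. Below the smallest such distance, nearby dense sets are all used or all unused, and dynamic programming can choose among them.

### 1.2 Previous Work

Min-sum clustering goes back to Sahni and Gonzalez [17]. For metrics without outliers, Bartal, Charikar, and Raz gave a polylogarithmic approximation and a primal-dual constant approximation with $O(k)$ clusters [5]. Behsaz, Friggstad, Salavatipour, and Sivakumar improved the ratio to $O(\log n)$ [6]. Approximation schemes exist for fixed $k$ [10, 14, 15]. For general $k$, it is NP-hard to beat $1.415$ in metrics [9] and $1.056$ for squared Euclidean distances [14].

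The closest work is by Banerjee, Ostrovsky, and Rabani [4]. They cover $(1-\epsilon)m$ points at cost $O(\epsilon^{-3})\cdot\mathrm{opt}$ in both settings. Our dual ascent is a variant of theirs, but our way of turning it into clusters is different and loses no points. The difficulty caused by the last cluster of such an ascent also appears in [2, 7].

For $k$-median with outliers, true constant approximations are due to Chen [8] and to Krishnaswamy, Li, and Sandeep [16]. They do not apply directly here, since multiplying distances by cluster sizes destroys the triangle inequality.

## 2 The Dual Ascent Algorithm and the Exchange Graph

Being at distance zero is an equivalence relation. If $\mathrm{opt}=0$, its $k$ largest classes form an optimal solution. Otherwise we try every power of two in the relevant range as an estimate of $\mathrm{opt}$, abandon runs that fail, and return the cheapest feasible output. So, after scaling, assume $1/2<\mathrm{opt}\le1$. Fix an optimal solution $A^*$ whose covered set $S^*$ has exactly $m$ points.

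Write $D(x,C)=\sum_{y\in C}d(x,y)$ and $D(X,C)=\sum_{x\in X}D(x,C)$. For any points $x,y$ and nonempty sets $C,C'$, averaging the triangle inequality gives
$$d(x,y)\le \rho\,\frac{D(x,C)+D(y,C)}{|C|},\tag{1}$$
$$D(x,C')\le \rho^2\frac{|C'|}{|C|}\big(D(x,C)+D(y,C)\big)+\rho\,D(y,C').\tag{2}$$
The *centre* $c_C\in V$ minimizes $D(\cdot,C)$. Let $\hat w(C)=\rho|C|\,D(c_C,C)$. Then $w(C)\le\hat w(C)\le2\rho\,w(C)$.

Fix $\lambda>0$. We maintain values $\alpha_j\ge0$ that are *feasible*, meaning
$$\alpha(C):=\sum_{j\in C}\alpha_j\le\lambda+\hat w(C)\qquad\text{for all }C.$$
We call $\alpha(C)$ the *mass* of $C$.

All points start active. At time $t$, each active point has $\alpha_j=t$, and frozen points keep their values. Let $\kappa=5\rho^4$. Time increases from $0$ until one of the following events applies.

- **join($x$):** An active point $x$ has $D(x,T)\le\kappa t$ for a listed set $T$. Freeze $x$. The *block* of this event is $\{x\}$, and its *witness* is the most recently listed such $T$.
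- **tight($T$):** No join applies, and a set $T$ containing an active point has $\alpha(T)=\lambda+\hat w(T)$. List $T$ and freeze its active points. They form the block, and $T$ is its witness.

We may also delete active points from the ground set at any moment, with centres still ranging over $V$. The next two lemmas allow this. Appendix A explains how to find the events.

**Lemma 3.** *Let $T$ be a listed set.*

*(i) Every $y\in T$ has $D(y,T)\le\alpha_y$.*

*(ii) Suppose $T'$ is listed after $T$ and meets $T$. If $t$ is at least the time at which $T$ was listed and $D(x,T)\le\kappa t$, then $D(x,T')\le\kappa t$.*

*Proof.* (i) Tightness of $T$ and feasibility for $T-y$ give
$$\alpha_y\ge\hat w(T)-\hat w(T-y)\ge\rho\big(D(c_T,T)+(|T|-1)\,d(c_T,y)\big)\ge D(y,T).$$

(ii) Let $y\in T\cap T'$. Let $v\in T'$ be active when $T'$ is listed, at time $t'$. No join applied to $v$, so (2) and (i) give
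$$\kappa t'<D(v,T)\le\big(2\rho^2|T|/|T'|+\rho\big)t'.$$
Hence $|T|\ge2\rho^2|T'|$. Since $\alpha_y\le t$, applying (2) again gives $D(x,T')\le\frac{\kappa+1}{2}t+\rho t\le\kappa t$. ∎

**Lemma 4.** *Let $\beta=12\rho\kappa$. At any moment, the set $F$ of frozen points can be partitioned in polynomial time into a solution $A$ with $\lambda|A|+\mathrm{cost}(A)/\beta\le\alpha(F)$.*

*Proof.* Process the blocks in reverse order. Each cluster starts as a listed set $S$, its *seed*, and acquires a set $\Gamma$ of *guests*. It is *live* when created. For a block $Z$ with time $t$ and witness $T$, do the following.

1. Each live cluster with $\alpha(\Gamma)\ge2|S|t$ gives up its unprocessed points, including those in $Z$, and ceases to be live.
2. If no point of $T$ is in a cluster, create a cluster with seed $T$.
3. Choose a cluster containing a point of $T$. The points of $Z$ that are in no cluster become its guests.

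All points of $T$ are unprocessed at this stage. An unprocessed point can be in a cluster only as a seed point of a live cluster. So the cluster chosen in step 3 is live and its seed $S$ meets $T$. At the end, the clusters partition $F$.

We claim that each new guest $x$ has $D(x,S)\le\kappa t$. We know $D(x,T)\le\kappa t$. This settles the case $S=T$ and, by Lemma 3(ii), the case where $S$ was listed after $T$. If $S$ was listed before $T$, it became a seed as the witness of a join that occurred after $T$ was listed. By Lemma 3(ii), $T$ was a more recent eligible witness for that join, a contradiction.

The earlier guests $\Gamma$ have values at least $t$ and mass less than $2|S|t$. Thus $|\Gamma|\le2|S|$ and $D(\Gamma,S)\le2\kappa|S|t$, so (1) gives $D(x,\Gamma)\le4\rho\kappa t$. Also $D(x,Z)\le t$ by Lemma 3(i). Each final cluster $C$ therefore has
$$w(C)\le w(S)+6\rho\kappa\,\alpha(\Gamma).$$
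The points it gave up have mass at most $\alpha(\Gamma)/2$, so $\alpha(C)\ge\lambda+w(S)+\alpha(\Gamma)/2\ge\lambda+w(C)/\beta$. Sum over the clusters. ∎

Run the ascent on $V$, and stop just before the event that would bring the number of frozen points to $m$ or more. Let $\pi$ be its time, $F$ the frozen set, and $\delta=m-|F|\ge1$. Points outside $F$ have $\alpha_j=\pi$. With $A$ from Lemma 4,
$$\lambda|A|+\frac{\mathrm{cost}(A)}{\beta}+\delta\pi+\sum_{j\in F-S^*}(\pi-\alpha_j)\;\le\;\alpha(S^*)\;\le\;\lambda k+2\rho.\tag{3}$$
The first inequality uses $|S^*-F|=\delta+|F-S^*|$. The second is feasibility for the clusters of $A^*$.

Call a solution $P$ *$\lambda$-good* if it covers at least $m$ points and
$$\mathrm{cost}(P)\le\beta\big(2\rho+\lambda(k+1-|P|)\big).\tag{4}$$
Let $P_\lambda$ be $A$ together with one cluster of $\delta$ points from the block of the final event. That cluster costs at most $\delta\pi$ by Lemma 3(i). So $P_\lambda$ is $\lambda$-good and covers exactly $m$ points.

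**The Exchange Graph.** Given two solutions, regard their clusters as distinct nodes and order them by nondecreasing size, breaking ties arbitrarily. For a node $e$, let $Z_e$ be the set of its points that lie in an earlier cluster of the other solution.

An *exchange forest* is obtained when each node $e$ chooses at most one parent $h(e)$ among the earlier clusters that it meets. It is bipartite, and it is acyclic because parents precede their children. We write $N(X)$ for the set of neighbours of a node set $X$.

**Lemma 5.** *In a bipartite forest with sides $A,B$, we can efficiently find at least $(|A|-|B|)/2$ disjoint sets $X\subseteq A$ with $|N(X)|<|X|$.*

*Proof.* Use induction on the number of nodes. If a node of $A$ is isolated, output it as a set and delete it. If a node of $B$ has degree at most one, delete it and its neighbour, if any.

Otherwise, root a tree and take a deepest node $q\in B$ in it. Its children are leaves. If it has at least two children, output two of them as a set and delete them. If not, $q$ has one child $v$ and a parent $u$. Delete $q$ and $v$, recurse, and add $v$ to the set containing $u$, if there is one.

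The quantity $|A|-|B|$ decreases only when a set is output, and then by at most two. ∎

## 3 Multiple Swap Analysis

**Theorem 6.** *Let $A,B$ be solutions such that $B$ covers at least as many points as $A$. Let $G=|A|-|B|$, and let $g$ be an integer with $1\le g\le G$. In polynomial time we can find a solution that has at most $|A|-g$ clusters, covers at least as many points as $A$, and costs $O\big(\mathrm{cost}(A)+\frac gG\,\mathrm{cost}(B)\big)$.*

If $G<144g$, then $B$ is such a solution, so assume $G\ge144g$. Let $W=\mathrm{cost}(A)+\mathrm{cost}(B)$. For a node $e$, let $\Pi_e$ be the set of its points that the other solution does not cover.

### 3.1 Choosing the Forest

For each $e\in B$, choose $R_e\subseteq\Pi_e$ of size $\min\{|\Pi_e|,|Z_e|\}$, and give its points distinct *sponsors* in $Z_e$. The set $R=\bigcup_eR_e$ is the *reserve*.

We next define disjoint *groups* of points. A group may receive an *anchor*, which is a point of $Z_e$ for the node $e$ that defines the group. The group then *visits* the earlier cluster containing its anchor.

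- Each point of $R$ is a group, anchored at its sponsor.
- If $e\in B$ has $|\Pi_e|<|Z_e|$, then $Y_e=Z_e$ is a group with a uniformly random anchor.
- For $e\in A$, the set $Y_e=Z_e\cup\Pi_e$ is a group. It receives a uniformly random anchor with probability $\xi_e=|Z_e|/|Y_e|$, and none otherwise. Take $\xi_e=0$ if $Y_e$ is empty.

All choices are independent. If $Y_e$ visits $f$, set $h(e)=f$. Every other node is a root. If $e\in B$ is a root, all points of $Z_e$ are sponsors. If it is not, then $R_e=\Pi_e$.

Let $f^+$ be the union of $f$ and the groups that visit it.

**Lemma 7.** *The anchors can be chosen deterministically so that $\sum_fw(f^+)=O(W)$ and, apart from at most one exceptional root, the roots $e\in A$ have total $|Y_e|$ at most $\sum_{e\in A}|\Pi_e|$.*

*Proof.* Bound $w(f^+)$ by the sum of $w(f)$, the terms $w(Y)+D(Y,f)$ for groups $Y$ visiting $f$, and the terms $D(Y,Y')$ for pairs of such groups. Let $\Phi$ be the expectation of this bound, summed over $f$. The terms $w(f)$ and $w(Y)$ contribute at most $2W$.

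Let $\Gamma_f$ be the set of visitors of $f$. In expectation, each point is the anchor of at most two visitors, so $\mathbb E|\Gamma_f|\le2|f|$. A visitor $x$ and its anchor $y$ lie in a common cluster $e$ with $|e|\ge|f|$. By (2),
$$D(x,f)\le\rho^2\big(D(x,e)+D(y,e)\big)+\rho D(y,f).$$
Hence $\sum_f\mathbb E\,D(\Gamma_f,f)=O(W)$. By (1) and independence, the pairs of distinct groups at $f$ contribute at most
$$\rho\,\frac{\mathbb E|\Gamma_f|}{|f|}\;\mathbb E\,D(\Gamma_f,f)\le2\rho\,\mathbb E\,D(\Gamma_f,f).$$
So $\Phi=O(W)$.

We derandomize by pipage rounding [1]. As a function of the $\xi_e$, the quantity $\Phi$ is multilinear of degree at most two with nonnegative coefficients. It is therefore concave along a direction that raises one variable, lowers another, and preserves
$$\sum_{e\in A}(1-\xi_e)|Y_e|=\sum_{e\in A}|\Pi_e|.$$
Repeatedly moving to the better endpoint leaves at most one fractional variable. Set it to zero, which does not increase $\Phi$, and call its node exceptional. Finally, fix the anchors by conditional expectations. ∎

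Define the *price* of a point $j$ as $\sum_{f:\,j\in f^+}D(j,f^+)$. The total price $W'$ of all points is $O(W)$.

### 3.2 Forming the Swaps

For $X\subseteq A$ and $N(X)\subseteq X'\subseteq B$, the operation **swap($X',X$)** closes the clusters in $X$ and opens an initially empty cluster for each node of $X'$. A point $j$ of a closed cluster $u$ is treated as follows.

- If $j\in Y_u$, it moves to $h(u)\in X'$, or is discarded if $u$ is a root.
- Otherwise $j\in Z_e$ for some $e\in B$. If $e$ is a root, then $j$ is a sponsor and is discarded. If $e$ is not a root, $j$ moves to $e$ when $e\in X'$, and to $h(e)$ otherwise. In the last case $h(e)$ is still open, since $e\notin N(X)$.

We may also add points of $\Pi_e-R_e$ to an opened root $e\in B$. A reserve point may be added to the $A$-cluster of its sponsor if that cluster is open.

Every resulting cluster is contained in some $f^+$. Each pair in it either was together in $A$ or includes a moved or added point. Thus the new cost is at most $\mathrm{cost}(A)$ plus the prices of the moved and added points.

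An *item* is a swap together with a set of added points. Its *gain* is a specified lower bound on $|X|-|X'|$. Its *balance* is the number of added points minus $\sum|Y_u|$ over its closed roots $u$. Its *price* is the total price of the added points and the points in its closed clusters. Discarded sponsors are counted separately.

**Lemma 8.** *We can find items with disjoint closed sets, disjoint added sets, and gains in $\{-1,0,1\}$, whose total gain is at least $G/4$ and whose total balance is at least $-|R|$. Each item of positive balance has gain at most $0$, closes no root, and adds $\Pi_e-R_e$ for one root $e\in B$.*

*Proof.* For a tree of the forest, let $\gamma$ be its number of $A$-nodes minus its number of $B$-nodes. Its *surplus* is $\max\{\gamma-1,0\}$ if its root is in $A$, and $\max\{\gamma,0\}$ otherwise.

Suppose the total surplus is at least $G/2$. Apply Lemma 5 to the trees of positive surplus after deleting their roots in $A$. This gives at least $G/4$ swaps $(N(X),X)$, each with gain $1$ and balance $0$.

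Otherwise, make at most one item from each tree.

- If its root is a non-exceptional node of $A$ and $\gamma\ge1$, swap the entire tree, with gain $1$.
- If its root is $e\in B$ and $\gamma\ge0$, swap the entire tree and add $\Pi_e-R_e$, with gain $0$.
- If its root is $e\in B$ and $\gamma<0$, open only $e$ and add $\Pi_e-R_e$, with gain $-1$.

Each tree contributes at least $\gamma$ minus its surplus, except that the exceptional tree may contribute one less. The total gain is thus at least $G/2-1\ge G/4$. By Lemma 7, the total balance is at least
$$\sum_{e\in B}|\Pi_e|-|R|-\sum_{e\in A}|\Pi_e|\ge-|R|.\qquad∎$$

### 3.3 Balancing the Outliers

*Proof of Theorem 6.* Let $p=4(g+8)/G$, so $p\le36g/G\le1/4$. Consider weights in $[0,1]$ on the items such that

1. the weighted gain is at least $g+8$;
2. the weighted balance is at least $-p|R|$;
3. the weighted price is at most $pW'$;
4. the weighted number of sponsors in closed clusters is at most $p|R|$.

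Giving every item weight $p$ is feasible. Compute a vertex of this polytope. It has at most four fractional weights.

Perform all items of weight $1$ as a single swap. Ignore fractional items of nonpositive balance. For a fractional item with weight $x$ and balance $\nu>0$, form a new cluster from the $\lfloor x\nu\rfloor$ cheapest of its added points. If $x\nu$ is not an integer, make one more of these points a singleton cluster. Each fractional item loses at most two units of gain, so at most $|A|-g$ clusters remain. Conditions 2–4 still hold.

The coverage has dropped by at most $2p|R|$. At least $(1-p)|R|\ge2p|R|$ reserve points have sponsors in open $A$-clusters. Adding the cheapest of them restores the coverage at a price of at most $\frac{2p}{1-p}W'\le3pW'$. The final cost is at most $\mathrm{cost}(A)+4pW'$. ∎

**Lemma 9.** *Let $k'\in\{k,k+1\}$. Given a $\lambda^*$-good solution with at most $k'$ clusters, we can find a solution with at most $k'$ clusters that covers at least $m$ points and costs $O(1+\lambda^*)$.*

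*Proof.* Follow the given solution by $P_{\lambda^*/2},P_{\lambda^*/4},\dots$, until the parameter is at most $1/n$. If all of these have at most $k'$ clusters, the last one costs $O(1)$ by (4).

Otherwise let $A=P_\lambda$ be the first with $|A|=k'+g>k'$, and let $B$ be its predecessor, which is $2\lambda$-good. Inequality (4) gives $\mathrm{cost}(A)=O(1)$ and $\lambda g\le2\rho+\lambda^*$. Since $G=|A|-|B|\ge k+1-|B|$, it also gives $\mathrm{cost}(B)=O(1+\lambda G)$. Apply Theorem 6. ∎

For $\lambda^*=3\rho$, inequality (3) shows that $P_{\lambda^*}$ has at most $k+1$ clusters. This proves Theorem 1.

## 4 Removing the Extra Cluster

By Lemma 9, Theorem 2 follows from the next statement.

**Theorem 10.** *For a sufficiently large constant $\lambda=\lambda(\rho)$, a $\lambda$-good solution with at most $k$ clusters can be found in polynomial time.*

No hidden constant in this section depends on $\lambda$. We may therefore assume that each $O(1)$ term is a small fraction of $\lambda$.

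Let $\alpha,\pi,F,A$ be as in (3). Then $|A|\le k$. If $|A|<k$, we return $P_\lambda$, so assume $|A|=k$. By Lemma 4 and (3), both $\mathrm{cost}(A)$ and $\pi$ are $O(1)$, and
$$\lambda k\le\alpha(F)\le\alpha(S^*)\le\lambda k+2\rho.$$
Every cluster $e$ has $\alpha(e)\le\lambda+2\rho w(e)$. It follows that
$$\sum_{e\in A}|\alpha(e)-\lambda|+\sum_{e\in A^*}|\alpha(e)-\lambda|=O(1).\tag{5}$$

Let $E=\{j:\alpha_j<\pi/2\}\subseteq F$. Its points are *early* and all others are *late*. Write $L(e)=e-E$. By (3), $\alpha(E-S^*)=O(1)$.

Put $s=\lambda/\pi=\Omega(\lambda)$ and $\ell(x,y)=s\,d(x,y)$. By (5), every cluster $e$ of $A$ or $A^*$ has $|e|\ge0.9s$ and $|L(e)|\le3s$.

### 4.1 Comparing with the Optimum

**Lemma 11.** *The clusters of $A$ and $A^*$ can be divided into pairs (one cluster from each solution), lone clusters, and minor clusters, so that*
$$\sum_{\text{pairs }\{e,e'\}}\alpha(e\triangle e')+\sum_{e\text{ lone}}\alpha(e\cap F\cap S^*)+\sum_{e\text{ minor}}\alpha(L(e))=O(1).$$
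*The points of $F\triangle S^*$ outside lone clusters have mass $O(1)$, and $A^*$ has no more lone clusters than $A$.*

*Proof.* Order the clusters of $A$ and $A^*$ as in Section 2. For each $e$, divide $Z_e\cup L(e)$ into parts: the sets $e\cap f$ for earlier clusters $f$, and the set $L(e)-Z_e$. Call a part of largest cardinality the *main part*, and call the points in the other parts *bad for $e$*.

*The bad points have mass $O(1)$.* There is an injection $\iota$ from the bad points of $e$ into $Z_e\cup L(e)$ that sends each point to a different part (compare [3]). If the main part holds more than half the points, map into it. Otherwise list the parts around a circle and shift by the size of the main part.

For a bad point $j$, set $(x,y)=(j,\iota(j))$ if $\iota(j)\in Z_e$, and $(x,y)=(\iota(j),j)$ otherwise. In the second case $x$ is late, so in both cases $\alpha_x\ge\alpha_j/2$. Also, $y$ lies in an earlier cluster $f$ that does not contain $x$. Put $x$ in a set $M_f$.

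For each $e$, a point occurs in at most two pairs $(x,y)$. Hence $|M_f|\le2|f|$, and (2) gives $\sum_fD(M_f,f)=O(1)$. By (1), $\sum_fw(f\cup M_f)=O(1)$. Feasibility gives
$$\alpha(M_f)\le\lambda-\alpha(f)+2\rho\,w(f\cup M_f).$$
By (5), the bad points have total mass at most $4\sum_f\alpha(M_f)=O(1)$.

*The forest.* Delete all bad points and all points of $E-S^*$ from both solutions, keeping the node order. This changes (5) and the sum in the lemma by $O(1)$. If the main part of $e$ was $e\cap f$ for an earlier $f$, set $h(e)=f$. Otherwise $e$ is a root. For a non-root, let $\mathrm{out}(e)=e\cap h(e)$.

Two clusters now share points only if one is the parent of the other. A non-root $e$ is the disjoint union of $\mathrm{out}(e)$ and the sets $\mathrm{out}(e')$ of its children, and all its late points lie in $\mathrm{out}(e)$. Consequently, nodes at depth two or more have no late points.

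Let $\varepsilon(e)$ be the sum of $|\alpha(e')-\lambda|$ over the subtree of $e$. By induction from the leaves, $\alpha(\mathrm{out}(e))$ is within $\varepsilon(e)$ of an integer multiple of $\lambda$. Since $\varepsilon(e)=O(1)$, that multiple is $0$ or $\lambda$. Call $e$ *heavy* in the second case.

A root $r$ has at most one heavy child. If it has one, pair the two. Their symmetric difference has mass at most $3\varepsilon(r)$. If it has none, call $r$ lone. It then shares mass at most $\varepsilon(r)$ with the other solution. All other nodes of the tree are minor, and their late points have total mass at most $\varepsilon(r)$. Summing over the roots proves the displayed bound.

*The last two claims.* Restore the deleted points. A point of $F\triangle S^*$ outside the lone clusters lies in the symmetric difference of a pair, is a late point of a minor cluster, or lies in $E-S^*$. Such points have mass $O(1)$. If $A$ and $A^*$ have $a$ and $a^*$ lone clusters, then
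$$\lambda(a^*-a)-O(1)\le\alpha(S^*)-\alpha(F)\le2\rho,$$
so $a^*\le a$. ∎

### 4.2 Sites, Zones and Plans

The algorithm constructs *sites*. A site $a$ has a centre $x_a$ and a core $K_a$.

- Each $e\in A$ with $\alpha(L(e))\ge2\lambda/3$ is an *old site*, with centre $c_e$ and core $L(e)$. Let $k_0$ be the number of old sites.
- For $x\in V$, let $K(x)$ consist of the $\lceil2s/3\rceil$ points of $V-F$ nearest to $x$, if there are that many. Let $r(x)$ be their largest distance from $x$. Scan the points with $s^2r(x)\le10$ in nondecreasing order of $r(x)$. Make $x$ the centre of a *new site* with core $K(x)$ if this set avoids all previous cores.

The cores are disjoint. Each has $\alpha(K_a)\ge2\lambda/3$, $\;2s/3\le|K_a|\le3s$, and $sD(x_a,K_a)=O(1)$. For distinct sites, feasibility for $K_a\cup K_{a'}$ gives $4\lambda/3\le\lambda+O(1)+O(s\,\ell(x_a,x_{a'}))$. Therefore
$$\ell(x_a,x_{a'})=\Omega(\pi).\tag{6}$$

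A lone cluster $C\in A^*$ has at least $0.9s$ points outside $F$. At least $0.23s$ of them are at distance $r(c_C)$ or more from $c_C$. Since $|C|D(c_C,C)\le2w(C)$, we get $s^2r(c_C)\le10w(C)\le10$. So some new site $a$ has $r(x_a)\le r(c_C)$ and a core that meets $K(c_C)$. Map $C$ to this site. Then $d(x_a,c_C)\le2\rho\,r(c_C)$, and hence
$$sD(x_a,L(C))=O(w(C)).\tag{7}$$

Every old site is paired or lone, and every lone cluster of $A$ is an old site. Call a site *used* if it is a paired old site or the image of a lone cluster of $A^*$. By Lemma 11, at most $k_0$ sites are used.

Let $b$ be a used site and $b'$ an unused site minimizing $t:=\ell(x_b,x_{b'})$. By (6), $t=\Omega(\pi)$. If there is no such pair, take $t=\infty$ and omit $b,b'$ below. The algorithm tries all these possibilities, and we analyze the correct one.

Join two sites when their centres are at $\ell$-distance less than $t$. In each connected *component*, the sites are all used or all unused. Let $\eta=1/(3\rho^2)$. The *zone* of a component consists of the late points within $\ell$-distance $\eta t$ of one of its centres. Points in the zones of different components are at $\ell$-distance at least $t/\rho^2-2\eta t=\eta t$. The remaining late points form the *outer zone*.

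Give each $e\in A$ a *bundle* $B_e$. If $e$ is an old site, $B_e$ is the part of $L(e)$ in the zone of its component. Otherwise $B_e=L(e)$. Since $\sum_{e\in A}sD(c_e,e)=O(1)$, only $O(1/t)$ points are left out, so
$$\sum_{e\in A}\alpha(L(e)-B_e)=O(1).\tag{8}$$

A *plan* first declares each component open or closed. The site $b$ must be open, and at most $k_0$ sites may be open. The open new sites and $b$ are *fresh*. A cluster of $A$ is *kept* unless it is $b$ or a closed old site. The *clients* are the late points outside the bundles of kept clusters.

The plan then serves some clients by *facilities*. A facility $i$ has a centre $c_i$, a scale $\sigma_i$ and an opening cost $\phi_i$. It serves client $j$ at cost $\sigma_id(j,c_i)$. There are two types.

1. Choose $c_i\in V$, a kept cluster $e$ or $e=\emptyset$ (with $B_\emptyset=\emptyset$), and an integer $\sigma_i$ with $\max\{0.9s,|B_e|\}\le\sigma_i\le2n$. Among the sets $C_i=B_e\cup X$ with $X\subseteq E$ and $|C_i|\le\sigma_i$, take one minimizing
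$$\phi_i=\lambda+2\rho\,\sigma_iD(c_i,C_i)-\alpha(C_i).$$
It can be found by sorting. Feasibility gives $\phi_i\ge\rho\,\sigma_iD(c_i,C_i)$.
2. Each fresh site $a$ has a facility with centre $x_a$, scale $s$ and opening cost $0$. The facility of $b$ is the *relay*.

The relay may serve any zone. Every other facility that belongs to a site, as its type 2 facility or through its bundle, may serve only the zone of that site's component. The remaining facilities may serve any zone.

The plan *covers* $E$, the bundles of kept clusters, and the served clients. Its *value* is the sum of three terms:

- the service costs;
- the opening costs, each paid once for every zone in which the facility is used;
- $\max\{\lambda-\alpha(L(e)),0\}$ for every closed old site $e$.

### 4.3 Finding a Cheap Plan

**Lemma 12.** *Some plan covers at least $m$ points and has value $O(1)$.*

*Proof.* Open exactly the used sites. The closed old sites are the lone clusters of $A$. Their early points have total mass $O(1)$, by Lemma 11 and the bound on $\alpha(E-S^*)$. By (5), they contribute $O(1)$ to the value.

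Ignore the zones at first. For each $C\in A^*$, serve its clients by one facility, as follows.

- *$C$ is lone.* Use the type 2 facility of its site. By (7), the cost is $O(w(C))$.
- *$C$ is minor.* Use centre $c_C$, scale $|C|$ and the empty bundle. The choice $X=C\cap E$ bounds the opening and service costs by $\lambda-\alpha(C)+\alpha(L(C))+O(w(C))$.
- *$C$ is paired with $e\in A$.* Let $f$ be the smaller of the two, and let $\omega=w(C)+w(e)$. Since $|C\cap e|\ge s/2$, inequality (1) gives $d(c_C,c_e)=O(\omega/(s|f|))$. Both clusters have at most $3s$ late points, so
$$|f|\,D\big(c_f,\;(C\cap e)\cup L(C)\cup L(e)\big)=O(\omega),\qquad sD(c_e,L(C))=O(\omega).$$
If $e=b$, use the relay. Otherwise use centre $c_f$, bundle $B_e$ and scale $|f|+|B_e|\le5|f|$. The choice $X=C\cap e\cap E$ bounds the opening and service costs by $\lambda-\alpha(e)+\alpha(e-C)+\alpha(L(e)-B_e)+O(\omega)$.

These bounds sum to $O(1)$ by (5), (8) and Lemma 11. Every point of $S^*$ is covered. If $t=\infty$, there is only one nonempty zone and we are done.

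Otherwise let $\eta'=\eta/(3\rho)$, and stop serving every client whose service cost exceeds $\eta't$. This loses $\Delta=O(1/t)$ clients.

Each chosen facility that belongs to a site has its centre within $\ell$-distance $O(1/s)=O(\pi/\lambda)\le\eta't$ of the site's centre. Its remaining clients therefore lie in the permitted zone. The remaining clients of any other facility are at $\ell$-distance less than $\eta t$ from each other. They meet at most one zone besides the outer zone, so its opening cost is paid at most twice.

We replace the lost clients by points of $K_{b'}$, all of which are clients. We claim that $|K_{b'}\cap S^*|=O(1/\pi)$. If $b'$ is old, it is lone and Lemma 11 gives the claim. If it is new, Lemma 11 gives the bound for points outside the lone clusters of $A^*$. A point $j\in K_{b'}$ in a lone cluster mapped to $a$ satisfies
$$t\le\rho\big(\ell(j,x_a)+\ell(j,x_{b'})\big).$$
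The right side sums to $O(1)$ over these points, by (7) and the bound on cores. So there are $O(1/t)=O(1/\pi)$ of them.

As $1/\pi=s/\lambda$, at least $s/2\ge\Delta$ points of $K_{b'}$ are unserved. The relay serves $\Delta$ of them at cost at most $\rho\big(\Delta t+sD(x_{b'},K_{b'})\big)=O(1)$. ∎

**Lemma 13.** *A plan that covers at least $m$ points and has value $O(1)$ can be found in polynomial time.*

*Proof.* The clients and permitted facilities of a zone depend only on whether its own component is open. Those of the outer zone are fixed. For each zone, each status of its component, and each number of clients to serve, Lemma 15 in Appendix A gives an $O(1)$-approximate way to serve them.

Combine these choices by a knapsack dynamic program over the zones. Its state records the number of open sites and the number of covered points, and it minimizes the value. By Lemma 12, the result has value $O(1)$. ∎

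### 4.4 From a Plan to a Clustering

A plan may use many more than $k$ facilities. We keep only the set $S$ that it covers, and cluster $S$ by the ascent.

**Lemma 14.** *Given a plan of value $O(1)$, we can partition its covered set $S$ into a solution $P$ with $\lambda|P|+\mathrm{cost}(P)/\beta<\lambda(k+1)$.*

*Proof.* Return to the state of the ascent at time $\pi/2$, before any event at that time. The frozen set is $E$. Delete the active points outside $S$ and continue until all points are frozen. The resulting values $\alpha'$ are feasible on $S$ and agree with $\alpha$ on $E$. By Lemma 4, it suffices to prove $\alpha'(S)<\lambda(k+1)$.

Let $J_i$ be the set of clients served by a facility $i$ of the plan, and let $v_i=\phi_i+\sigma_iD(c_i,J_i)$. Then $\sum_iv_i=O(1)$. We have $|J_i|\le3s$, since any $\lceil3s\rceil$ of its clients would have mass at least $3\lambda/2$ and, by feasibility, at most $\lambda+O(v_i)$.

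For a type 2 facility, feasibility of $\alpha'$ now gives $\alpha'(J_i)\le\lambda+O(v_i)$.

For a type 1 facility with bundle $B_e$, we have $\hat w(C_i\cup J_i)=O(v_i)$ and $\lambda-\alpha(C_i)\le v_i$. Applying feasibility of $\alpha$ and of $\alpha'$ to $C_i\cup J_i$ gives
$$\pi|J_i|\le2\alpha(J_i)=O(v_i),\qquad\alpha'(B_e\cup J_i)\le\alpha(B_e)+O(v_i).\tag{9}$$
If $\alpha(B_e)\le\phi_i$, then $\alpha'(J_i)=O(v_i)$. Otherwise say that $i$ *carries* $e$.

We can arrange that each kept cluster $e$ has at most one carrier. Let $i_0$ be a carrier of smallest scale. For any other carrier $i$, inequality (1) gives
$$\sigma_{i_0}\,d(c_i,c_{i_0})\le\frac{\phi_i+\phi_{i_0}}{|B_e|}\le2\pi.$$
By (9), moving $J_i$ to $i_0$ costs at most $\rho(v_i+2\pi|J_i|)=O(v_i)$. After all these moves we still have $\sum_iv_i=O(1)$, so the preceding bounds apply to the new client sets.

If a kept cluster $e$ has no carrier, feasibility for $(e\cap E)\cup B_e$ gives
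$$\alpha'(B_e)\le\alpha(L(e))+\big(\lambda-\alpha(e)\big)+2\rho w(e).$$
Summing all the bounds and using (5),
$$\alpha'(S)\le\alpha(E)+\sum_{e\text{ kept}}\alpha(L(e))+\lambda\cdot\#\{\text{fresh sites}\}+O(1).$$
At most $k_0$ sites are open, so the number of fresh sites is at most the number of old sites that are not kept. Hence
$$\alpha'(S)\le\alpha(F)+\sum_{e\in A\text{ not kept}}\big(\lambda-\alpha(L(e))\big)+O(1).$$
The closed old sites contribute at most the value of the plan. The site $b$, if it is old, contributes at most $\lambda/3$. So $\alpha'(S)\le\lambda k+\lambda/3+O(1)<\lambda(k+1)$. ∎

Apply Lemma 14 to the plan of Lemma 13. The resulting solution has at most $k$ clusters and is $\lambda$-good. This proves Theorem 10, and with it Theorem 2.

## 5 An Example Where the Extra Cluster Appears

No choice of the constant $\lambda$ avoids the case treated in Section 4. Let $\rho=k=1$, $\lambda\ge3$ and $m>\lambda/2+1$. Take a set $X$ of $m-1$ coincident points. Very far from it, place a set $Y$ of $m$ points at mutual distance $1/\binom m2$. The optimum is $\{Y\}$, with cost $1$.

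The set $X$ becomes tight at time $\lambda/(m-1)$, before $Y$ does at time $(\lambda+2)/m$. Thus $A=\{X\}$ already has $k$ clusters and is one point short. Adding a point of $Y$ to $X$ is arbitrarily expensive, so $X$ must be abandoned. The plan does this by closing the old site $X$ and opening a new site in $Y$.

## References

[1] A. Ageev and M. Sviridenko. Pipage rounding: a new method of constructing algorithms with proven performance guarantee. *J. Comb. Optim.*, 2004.

[2] S. Ahmadian and C. Swamy. Approximation algorithms for clustering problems with lower bounds and outliers. ICALP 2016.

[3] V. Arya, N. Garg, R. Khandekar, A. Meyerson, K. Munagala, and V. Pandit. Local search heuristics for $k$-median and facility location problems. *SIAM J. Comput.*, 2004.

[4] S. Banerjee, R. Ostrovsky, and Y. Rabani. Min-sum clustering (with outliers). APPROX 2021. arXiv:2011.12169.

[5] Y. Bartal, M. Charikar, and D. Raz. Approximating min-sum $k$-clustering in metric spaces. STOC 2001.

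[6] B. Behsaz, Z. Friggstad, M. R. Salavatipour, and R. Sivakumar. Approximation algorithms for min-sum $k$-clustering and balanced $k$-median. *Algorithmica*, 2019.

[7] M. Charikar, S. Khuller, D. Mount, and G. Narasimhan. Algorithms for facility location problems with outliers. SODA 2001.

[8] K. Chen. A constant factor approximation algorithm for $k$-median clustering with outliers. SODA 2008.

[9] V. Cohen-Addad, Karthik C. S., and E. Lee. On approximability of clustering problems without candidate centers. SODA 2021.

[10] W. Fernandez de la Vega, M. Karpinski, C. Kenyon, and Y. Rabani. Approximation schemes for clustering problems. STOC 2003.

[11] Z. Friggstad, K. Khodamoradi, M. Rezapour, and M. R. Salavatipour. Approximation schemes for clustering with outliers. *ACM Trans. Algorithms*, 2019.

[12] Z. Friggstad and P. Wu. Multiple swap local search approximations for uniform-cost capacitated facility location with extensions to outliers. arXiv:2610.41187, 2026.

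[13] K. Jain and V. Vazirani. Approximation algorithms for metric facility location and $k$-median problems using the primal-dual schema and Lagrangian relaxation. *J. ACM*, 2001.

[14] Karthik C. S., E. Lee, Y. Rabani, C. Schwiegelshohn, and S. Zhou. On approximability of $\ell_2^2$ min-sum clustering. SoCG 2025.

[15] Karthik C. S., E. Lee, Y. Rabani, C. Schwiegelshohn, and S. Zhou. A fixed parameter sublinear time approximation scheme for metric min-sum clustering. arXiv:2610.15148, 2026.

[16] R. Krishnaswamy, S. Li, and S. Sandeep. Constant approximation for $k$-median and $k$-means with outliers via iterative rounding. STOC 2018.

[17] S. Sahni and T. Gonzalez. P-complete approximation problems. *J. ACM*, 1976.

## Appendix A: Finding Events and Serving a Zone

**Events.** The time of the next join is computed directly from the listed sets. For the next tight event, enumerate a centre $c$, a size $\sigma$, and the number $a\ge1$ of active members. The best set with these parameters contains the $a$ active points nearest to $c$ and the $\sigma-a$ frozen points with the largest values of $\alpha_j-\rho\sigma d(j,c)$. A linear equation gives the time at which its constraint becomes tight, and we take the earliest such time.

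There are at most $n$ events. Each multiplies a common denominator of the values by at most $\max\{n,\kappa\}$, so all numbers have polynomial length.

**Zones.** We adapt the primal-dual algorithm of [7, 13] by giving priority to smaller scales.

**Lemma 15.** *Given facilities $(c_i,\sigma_i,\phi_i)$ with $\phi_i\ge0$, a set of clients, and a number $q$, we can serve $q$ clients at a total opening and service cost within a factor $3\rho^2+2$ of the minimum.*

*Proof.* Assume $q\ge1$, and let $v^*$ be the minimum. Guess the largest opening cost in an optimal solution and remove all more expensive facilities.

Raise values $u_j$ uniformly for the active clients. Client $j$ contributes $\max\{u_j-\sigma_id(j,c_i),0\}$ to facility $i$, which is *paid* once its contributions reach $\phi_i$. An event takes a paid facility $i$ and freezes all active clients with $u_j\ge\sigma_id(j,c_i)$, with $i$ as their witness.

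Stop at the event that would bring the number of frozen clients to $q$ or more. Let $\theta$ be its time and $J$ the set of clients frozen before it. No facility is overpaid, and $u(J)+\theta(q-|J|)$ is the sum of the $q$ smallest values. So this sum is at most $v^*$.

Scan the witnesses of $J$ by nondecreasing scale. Open each one that shares no positive contributor with a previously opened one. All their positive contributors lie in $J$, so the opening costs total at most $u(J)$.

If the witness $i$ of $j\in J$ is not opened, it shares a positive contributor $y$ with an opened facility $i'$, where $\sigma_{i'}\le\sigma_i$ and $u_y\le u_j$. Thus
$$\sigma_{i'}\,d(j,c_{i'})\le\rho^2(u_j+2u_y)\le3\rho^2u_j.$$
Finally, open the facility of the last event, at cost at most $v^*$, and serve $q-|J|$ further clients there at cost at most $\theta$ each. The total is at most $(3\rho^2+2)v^*$. ∎
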